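\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Universality of voter model persistence and coarsening in two dimensions\\ \bigskip
Universalit\'e de la persistance et de la croissance des domaines pour les mod\`eles du votant dans le plan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dornic, Chat\'e, Chave and Hinrichsen proposed that the logarithmic laws of the planar voter model come from a conservation law and do not require duality. We prove this for finite range spin systems on $\Z^2$ with two absorbing states and nondegenerate rates in which the number of ones and the sum of their positions are martingales. No duality, attractiveness, symmetry or small parameter is assumed.

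For all these systems, the probability that a site stays in state $1$ up to time $t$ is $\exp\{-(\kappa(\rho)+o(1))\log^2t\}$. The constant is given by a variational formula and depends only on the initial density $\rho$, not on the rates. We also obtain, with exact constants, the $1/\log t$ law for the mean flip rate, the $\log t/t$ law for the survival of a single opinion, and the central limit theorem for occupation times.

\medskip\noindent
{\it MSC} 2020. Primary 60K35, 60F10; Secondary 82C22.\\
{\it Key words and phrases.} Voter model, universality, persistence, large deviations.
\end{abstract}

\section{Introduction and main results}

\subsection{Balanced voter models}

Let $(\eta_t)_{t\ge0}$ be the spin system on $\{0,1\}^{\Z^2}$ with generator
\[
\Omega F(\eta)=\sum_{x\in\Z^2}c(x,\eta)\big(F(\eta^x)-F(\eta)\big),
\]
where $\eta^x$ is $\eta$ flipped at $x$. The rates are nonnegative, translation invariant and of finite range. A nearest neighbour bond is \emph{discordant} if its ends carry different spins. We call the system a \emph{balanced voter model} if the following hold.
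\begin{itemize}
\item[(V1)] The constant configurations $\mathbf 0$ and $\mathbf 1$ are absorbing, and $c(x,\eta)>0$ whenever $x$ is an end of a discordant bond.
\item[(V2)] For every $\eta$ with finitely many ones and every affine function $f$,
\[
\sum_x f(x)\big(1-2\eta(x)\big)c(x,\eta)=0 .
\]
\end{itemize}
Condition (V2) says that $\sum_x\eta_t(x)$ and $\sum_x x\,\eta_t(x)$ are martingales. With $\xi_n$ the indicator of $[-n,n]^2$, put
\begin{equation}\label{D}
D_{ij}=\lim_{n\to\infty}\frac1{8n^2}\sum_x x_ix_j\big(1-2\xi_n(x)\big)c(x,\xi_n),
\qquad \gamma=\sqrt{\det D}.
\end{equation}
Lemma \ref{Lstr} shows that $D$ exists and is positive definite. Here are some examples.

(a) The classical voter model, in which each site copies a uniformly chosen neighbour at rate $1$, is balanced with $\gamma=1/4$. A linear voter model whose kernel has finite range and charges the nearest neighbours is balanced if and only if the kernel is centred.

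(b) Let $d_x$ be the number of discordant bonds at $x$. Let each discordant bond, with its one at $x$ and its zero at $x'$, contribute the rate
\[
a_0+a_1(d_x-d_{x'})+a_2 1_{\{d_x=4\}}+a_3 1_{\{d_{x'}=4\}},
\]
assumed positive, to both $x$ and $x'$. In (V2) only the term in $a_1$ needs comment. Its horizontal drift is a multiple of the sum of $(b+t)(l-r)$ over unit squares, where $b,t,l,r$ indicate discordance of the bottom, top, left and right sides. By parity the summand equals $l-r$, so the sum vanishes.

(c) Take any balanced model, and let each $2\times2$ block in a checkerboard state add a common rate $w\ge0$ to each of its four sites. The result is balanced for every local function $w$, however large. Such models are in general neither attractive nor symmetric.

\subsection{Asymptotic behaviour of the classical model}

Let $\P_\rho$ denote the law of the process started from the Bernoulli product measure with density $\rho\in(0,1)$, and let
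\[
T_t=\int_0^t\eta_s(0)\,ds .
\]
For the classical model, duality with coalescing random walks gives four basic results. A bond is discordant at time $t$ with probability asymptotic to $2\pi\rho(1-\rho)/\log t$. The process started from a single one survives until time $t$ with probability asymptotic to $\log t/(\pi t)$ (Bramson and Griffeath \cite{BG}). The fluctuations of $T_t$ are Gaussian on the scale $t/\sqrt{\log t}$ (Cox and Griffeath \cite{CG}). Finally,
\begin{equation}\label{known}
-\log\P_\rho(T_t=t)\asymp\log^2t,\qquad
-\log\P_\rho(T_t\ge\alpha t)\asymp\log t\quad(\rho<\alpha<1).
\end{equation}
In each relation of \eqref{known}, one bound is due to Bramson, Cox and Griffeath \cite{BCG} and the other to Maillard and Mountford \cite{MM}. The latter paper is our starting point.

\subsection{Results}

Let $\cL=\Delta+\frac12\,y\cdot\nabla$ on $\R^2$. Let $\cV_\rho$ be the set of continuous radial functions $V\colon\R^2\to[0,1]$ such that $V(0)=0$, $V(y)\to1-\rho$ as $|y|\to\infty$, and the distribution $\cL V$ belongs to $L^2$. With the convention $0/0=0$, define
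\begin{equation}\label{kappa}
I(V)=\int_{\R^2}\frac{(\cL V)^2}{V(1-V)}\,dy,\qquad
\kappa(\rho)=\frac1{32\pi}\inf_{V\in\cV_\rho}I(V).
\end{equation}
The three theorems below hold for every balanced voter model and every $\rho\in(0,1)$.

\begin{theorem}\label{T1}
The persistence probability satisfies
\[
\lim_{t\to\infty}\frac{-\log\P_\rho(T_t=t)}{\log^2t}=\kappa(\rho).
\]
In particular, the limit does not depend on the rates. Moreover,
\begin{equation}\label{kbounds}
\frac{1-\rho}{2}\le\kappa(\rho)\le\frac{1-\rho}{2\rho}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
As $t\to\infty$,
\begin{equation}\label{flip}
\frac1t\int_0^t\E_\rho\,c(0,\eta_s)\,ds\sim\frac{8\pi\gamma\,\rho(1-\rho)}{\log t}.
\end{equation}
If instead $\eta_0$ has a single one, then
\begin{equation}\label{surv}
\P(\eta_t\ne\mathbf 0)\sim\frac{\log t}{4\pi\gamma\,t}.
\end{equation}
\end{theorem}

By (V1) and \eqref{flip}, the density of discordant bonds, averaged over $[0,t]$, is of exact order $1/\log t$.

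\begin{theorem}\label{T3}
Under $\P_\rho$, the variable $\sqrt{\log t}\,(T_t/t-\rho)$ converges in law to a centred Gaussian with variance $2\rho(1-\rho)\log2$. For each $\alpha\in(\rho,1)$ there is $C<\infty$ such that $\P_\rho(T_t\ge\alpha t)\ge t^{-C}$ for large $t$.
\end{theorem}

Thus the separation found in \cite{MM} between the maximal deviation and all the others holds throughout the class.

\section{Discussion}

Dornic, Chat\'e, Chave and Hinrichsen \cite{DCCH} simulated planar rules that have two absorbing states and conserve the magnetization in the mean, but lack the coalescing dual. They observed logarithmic coarsening with an effective diffusion constant, and conjectured that this conservation law suffices for voter behaviour. Theorems \ref{T1}--\ref{T3} establish such a universality class under the additional hypothesis that the first spatial moment is conserved in the mean. This hypothesis is the gradient condition of hydrodynamics (see Lemma \ref{Lstr}). Example (b) lies in the family of pair rules of \cite{DCCH}.

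Some hypothesis beyond conservation of mass is needed. In a linear voter model with a drift, consider the ancestors of the origin at $\lfloor t^{3/10}\rfloor$ equally spaced times in $[0,t]$. They are all distinct except with probability $\exp(-t^{1/5}/C)$. The persistence probability is then at most stretched exponential, and Theorem \ref{T1} fails.

For the classical model, the decay $\exp(-\mathrm{const}\cdot\log^2t)$ was observed numerically in \cite{BFK}. Howard and Godr\`eche \cite{HG} derived a formal expansion of the constant in powers of $1-\rho$, with first term $(1-\rho)/2$. The bounds \eqref{kbounds} confirm that term. The closest rigorous work on nonlinear planar voter models that we know is the perturbation theory of Cox and Perkins \cite{CP}, which treats monotone cancellative systems close to the voter model, in a regime of coexistence.

Duality is replaced here by one deterministic inequality, Lemma \ref{Lkey}. It shows that where the density on the scale $\sqrt t$ is $u$, the average flip rate must be close to $8\pi\gamma\,u(1-u)/\log t$, whatever the local structure of the configuration. The nonlinear part of the drift is carried by discordant bonds, so it is smaller than the linear part by a factor $\log t$. Lemma \ref{Lkey} is an $H^{-1}$ computation, in the spirit of Chang and Yau \cite{CY} and of the covariance proof of clustering for linearly interacting diffusions \cite{Sw}. The use of tilted dynamics and exponential martingales follows the scheme of Kipnis, Olla and Varadhan \cite{KOV}. For linear voter models, the Feller diffusion in the proof of \eqref{surv} is the total mass of the super-Brownian limit of \cite{CDP}.

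Two questions remain open. We do not treat non-gradient rules, so the general pair rule of \cite{DCCH} is not covered. Nor do we extend to all balanced models the polynomial upper bound of \cite{BCG} on $\P_\rho(T_t\ge\alpha t)$.

\section{Proofs}

We write $\zeta=1-\eta$, $\beta=1-\rho$ and $c_x=c(x,\eta)$. The scalar product and norm of $\ell^2(\Z^2)$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$, and $\nabla_1,\nabla_2$ are the forward differences. Let $\Lambda_\ell=[-\ell,\ell)^2\cap\Z^2$, and let $\zeta^{(\ell)}$ be the average of $\zeta$ over $\Lambda_\ell$. Constants $C$ may depend on the rates, on $\rho$ and on fixed test functions. The number $R$ is a fixed power of $2$, large in terms of the rates.

Two facts are used throughout. At both ends of a discordant bond, $c_x\ge1/C$. A local function that vanishes at $\mathbf0$ and $\mathbf1$, such as $c_x$, vanishes unless there is a discordant bond within a bounded distance.

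\subsection{Proof of Theorem \ref{T1}}

We begin with two lemmas on which all three theorems rest. We then reduce Theorem \ref{T1} to two propositions.

\begin{lemma}\label{Lstr}
The matrix $D$ exists and is positive definite. There is a symmetric, irreducible, finite range random walk generator $\cA\phi(x)=\sum_za(z)(\phi(x+z)-\phi(x))$ with $\sum_za(z)z_iz_j=2D_{ij}$ such that, for finitely supported $\phi$,
\begin{equation}\label{grad}
\Omega\la\phi,\zeta\ra=\la\cA\phi,\zeta\ra+\sum_{i,j}\la\nabla_i\nabla_j\phi,r_{ij}\ra .
\end{equation}
Here $r_{ij}(x)$ is the translate by $x$ of a local function that vanishes at $\mathbf0$ and at $\mathbf1$.
\end{lemma}

\begin{proof}
Expand $(1-2\eta(0))c_0$ in the monomials $\eta_A=\prod_{x\in A}\eta(x)$. There is no constant term. Grouping translates gives a finite sum $\sum_A\sum_zb_A(z)\eta_{A+z}$, where $A$ runs over representatives of translation classes. Hence
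\[
\Omega\la\phi,\eta\ra=\sum_A\sum_x(b_A*\phi)(x)\,\eta_{A+x}.
\]
The monomials are linearly independent as functions of finite configurations. So (V2) says that convolution with each $b_A$ annihilates affine functions. The Laurent polynomial of $b_A$ then vanishes to second order at $(1,1)$, so this convolution is a finite combination of shifted second differences. Therefore
\begin{equation}\label{hij}
\Omega\la\phi,\eta\ra=\sum_{i,j}\la\nabla_i\nabla_j\phi,h_{ij}\ra
\end{equation}
for local functions $h_{ij}=h_{ji}$ vanishing at $\mathbf0$. For finite $\eta$ this holds for every $\phi$. Taking $\phi=x_ix_j$ shows that the limit \eqref{D} exists and equals $h_{ij}(\mathbf1)$.

Fix a unit vector $e$. Let $\eta$ be the indicator of $\{|e\cdot x|\le n,\ |e^\perp\cdot x|\le n^3\}$ and let $\phi(x)=(e\cdot x)^2-n^2$. The right side of \eqref{hij} is $8n^4\,e\cdot De+O(n^3)$. The left side is $\sum_x\phi(x)(1-2\eta(x))c_x$. All its terms are nonnegative, except for $O(n)$ terms of size $O(n^2)$ near the short sides of the rectangle. At least $n^3/C$ disjoint discordant bonds $xx'$ cross the long sides and satisfy $|\phi(x)|+|\phi(x')|\ge n/C$. The left side is thus at least $n^4/C$ for large $n$, and $e\cdot De>0$.

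The convex cone generated by the matrices $(z_iz_j)$, $z\in\Z^2$, is dense in the positive semidefinite matrices, so it contains every positive definite one. Applying this to $D-\eps\,\mathrm{Id}$ gives rates $a(z)$ that charge the nearest neighbours. The operator $\sum D_{ij}\nabla_i\nabla_j-\cA$ annihilates quadratic polynomials, so it is a combination of shifted third differences. In \eqref{hij}, write $h_{ij}=D_{ij}\eta+(h_{ij}-D_{ij}\eta)$, and in the third order terms move one difference onto $\eta$. All remainders vanish on constant configurations. Passing from $\eta$ to $\zeta$ gives \eqref{grad}.
\end{proof}

Put $\hat x=D^{-1/2}x$. In the variable $y=\hat x/\sqrt S$, the operator $S\cA$ approximates $\Delta$, and $(\gamma S)^{-1}\sum_x$ approximates $\int dy$. We write $x_S(y)=\lfloor\sqrt S D^{1/2}y\rfloor$.

For $0<\lambda\le1$, let $g_\lambda$ be the convolution kernel of $(\lambda-\cA)^{-1}$, so that $\lambda g_\lambda$ is a probability. The symbol $\hat a(\omega)$ of $-\cA$ is comparable to $|\omega|^2$ on $[-\pi,\pi]^2$. Fourier inversion and the local central limit theorem give
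\begin{equation}\label{green}
G_\lambda:=g_\lambda(0)=\frac{\log(1/\lambda)}{4\pi\gamma}+O(1),\qquad
\|g_\lambda\|^2\le\frac C\lambda,\qquad
g_\lambda(x)\ge\frac1C\ \text{ for }|x|\le\frac3{\sqrt\lambda}.
\end{equation}

A \emph{cutoff at scale} $\ell\ge1$ is a function $\psi\colon\Z^2\to[0,1]$, supported in $\Lambda_{2\ell}$, with first differences at most $C/\ell$ and second differences at most $C/\ell^2$. It is \emph{standard} if it equals $1$ on $\Lambda_\ell$. Given a cutoff and $\theta\in[0,1]$, set $w=\psi(\zeta-\theta)$ and
\begin{gather*}
\Phi=\la w,g_\lambda*w\ra,\qquad \cC=\sum_x\psi(x)^2c_x,\qquad
Z=\sum_{x\in\Lambda_{R\ell}}(\zeta(x)-\theta)^2,\\
\cE=\|w\|^2-\lambda\Phi=\frac12\sum_{x,x'}\lambda g_\lambda(x-x')\big(w(x)-w(x')\big)^2 .
\end{gather*}

\begin{lemma}\label{Lkey}
For every configuration and every $\delta\in(0,1]$,
\begin{equation}\label{key}
\big|\Omega\Phi+2\cE-G_\lambda\cC\big|\le\delta\,\cE+\frac C\delta\Big(\cC+\frac Z{\lambda\ell^2}\Big).
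\end{equation}
Also $0\le\Phi\le\|w\|^2/\lambda$, and a flip at $x$ changes $\Phi$ by at most $3\psi(x)/\lambda$. If $\zeta$ has finite support, the same holds with $\psi\equiv1$ and $\theta=0$, without the term in $Z$.
\end{lemma}

\begin{proof}
Let $f=g_\lambda*w$. A flip at $x$ changes $\Phi$ by $2(1-2\zeta(x))\psi(x)f(x)+G_\lambda\psi(x)^2$, and both $|f|$ and $G_\lambda$ are at most $1/\lambda$. By \eqref{grad} and $\sum_x\cA(\psi f)(x)=0$,
\[
\Omega\Phi-G_\lambda\cC=2\la\cA(\psi f),\zeta-\theta\ra+2\sum_{i,j}\la\nabla_i\nabla_j(\psi f),r_{ij}\ra .
\]
The quadratic form $\cE$ has multiplier $\hat a/(\lambda+\hat a)$. By Plancherel's identity,
\[
\la\cA f,w\ra=-\cE,\qquad\|\nabla_i\nabla_jf\|^2\le C\cE,\qquad
\|\nabla_if\|^2\le C\cE/\lambda,\qquad\|f\|^2\le Z/\lambda^2 .
\]
Put $Y=Z/(\lambda\ell^2)$, and let $\mathcal T$ be $\cA$ or $\nabla_i\nabla_j$. The commutator $\mathcal T(\psi f)-\psi\mathcal Tf$ is supported within a bounded distance of $\Lambda_{2\ell}$. By the product rule its norm is at most $C(\ell^{-1}\sum_i\|\nabla_if\|+\ell^{-2}\|f\|)$. On its support, $\zeta-\theta$ and $r_{ij}$ have squared norm at most $CZ$, because $(\zeta-\theta)^2\ge1/4$ at one end of each discordant bond. The commutators therefore contribute at most $C(\sqrt{\cE Y}+Y)$.

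What remains is $-2\cE+2\sum\la\nabla_i\nabla_jf,\psi r_{ij}\ra$. If $r_{ij}(x)\ne0$, there is an end $z$ of a discordant bond near $x$, and $\psi(x)^2\le C\psi(z)^2c_z+C\ell^{-2}$. So $\|\psi r_{ij}\|^2\le C(\cC+Y)$. Young's inequality now gives \eqref{key}. When $\psi\equiv1$ there are no commutators and no term $\ell^{-2}$.
\end{proof}

Next we regularize the variational problem. For $r=|y|$, let $\xi(r)=\int_r^\infty e^{-z^2/4}\,dz/z$. If $V(y)=f(\xi(r))$, then $\cL V=\xi'(r)^2f''(\xi)$ and
\[
I(V)=\int_0^\infty\frac{f''(\xi)^2}{f(\xi)(1-f(\xi))}\,W(\xi)\,d\xi,\qquad W(\xi(r))=2\pi r^{-2}e^{-3r^2/4}.
\]
The weight $W$ is bounded on bounded sets, and $W(\xi)\asymp e^{2\xi}$ at infinity. The boundary conditions become $f(0)=\beta$ and $f(\infty)=0$.

For $k\ge4$, call $V\in\cV_\rho$ \emph{$k$-regular} if $f$ is convex and $C^2$, is affine near $0$, and is a positive multiple of $e^{-k\xi}$ near infinity. In that case $0<V\le\beta$ on $\R^2_*=\R^2\setminus\{0\}$. The function
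\begin{equation}\label{N}
N=\frac{\cL V}{V(1-V)}
\end{equation}
is then continuous and nonnegative on $\R^2_*$, vanishes for large $|y|$, and satisfies $|y|^2N(y)\to k^2$ as $y\to0$.

\begin{lemma}\label{Lreg}
For every $k\ge4$, the infimum in \eqref{kappa} is unchanged if it is restricted to $k$-regular functions.
\end{lemma}

\begin{proof}
Let $I(V)<\infty$, and let $f_*$ be the convex envelope of $f$. It has the same boundary values. It is affine on each component of $\{f_*<f\}$, and $f_*'=f'$ at interior contact points. Hence $f_*'$ is locally absolutely continuous, with $0\le f_*''\le|f''|1_{\{f_*=f\}}$. Replacing $f$ by $f_*$ does not increase $I$. So we may assume that
\[
f(\xi)=\int(z-\xi)_+\,p(z)\,dz,\qquad p=f''\ge0.
\]
Since $f$ is nonincreasing, the Cauchy--Schwarz inequality gives
\[
f(T)^2\le\Big(\int_T^\infty\frac{p^2W}{f}\Big)\,f(T)\int_T^\infty\frac{(z-T)^2}{W(z)}\,dz .
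\]
Thus $f(T)=o(e^{-2T})$. Put $\eps=f(T-1)+e^{-3T}$, and on $(T,\infty)$ replace $p(z)$ by $k^2\eps e^{-k(z-T)}$. On $[0,T]$ this changes $f$ by
\[
\eps\big(1+k(T-\xi)\big)-f(T)-|f'(T)|(T-\xi)\in[0,\eps(1+kT)].
\]
The contribution of $[0,T]$ to $I$ therefore grows by at most a factor $1+o(1)$. The contribution of $(T,\infty)$ is $O_k(\eps e^{2T})=o(1)$.

Now fix a large $T$. The new $f$ is bounded away from $0$ and $1$ on $[0,T+1]$. Set $p=0$ on a short interval at the origin. Then approximate $p$ in $L^2[0,T+1]$ by continuous nonnegative functions that vanish near $0$ and match the exponential tail. Finally, multiply by a constant close to $1$ to restore $f(0)=\beta$. Each of these operations changes $I$ by an arbitrarily small amount.
\end{proof}

Write $H(t)=-\log\P_\rho(T_t=t)$. This function is nondecreasing.

\begin{proposition}\label{P1}
There is $k\ge4$ such that $\limsup_{t\to\infty}H(t)/\log^2t\le I(V)/(32\pi)$ for every $k$-regular $V$.
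\end{proposition}

\begin{proposition}\label{P2}
We have $\liminf_{t\to\infty}H(t)/\log^2t\ge\kappa(\rho)$.
\end{proposition}

The two propositions and Lemma \ref{Lreg} give the limit in Theorem \ref{T1}. To prove \eqref{kbounds}, let $N_0=8/r^2$, so that $\Delta N_0=N_0^2/2$. Suppose that $V\in\cV_\rho$ is increasing in $r$, has bounded derivative, and satisfies $V'=O(r^b)$ at $0$ for some $b>1$. Integration by parts gives $\int N_0\cL V=\frac12\int N_0^2V+8\pi\beta$. Hence
\[
\int\frac{(\cL V)^2}V=16\pi\beta+\int\frac{(\cL V-N_0V)^2}{V}.
\]
Applied to $k$-regular functions, this gives $\kappa(\rho)\ge\beta/2$.

For the other bound, take the radial solution of $\cL V=N_0V$ that behaves like $r^{\sqrt8}$ at $0$. The equation reads $(re^{r^2/4}V')'=8e^{r^2/4}V/r$. So $V$ increases, and $V'\le CV/r^3$ for $r\ge1$. Thus $V$ has a finite limit, which we normalize to be $\beta$. Since $1-V\ge\rho$, we get $I(V)\le16\pi\beta/\rho$. \qed

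\subsection{Proof of Proposition \ref{P1}}

We freeze the origin and add a selection in favour of ones, chosen so that the density of zeros becomes $V(\hat x/\sqrt s)$. The cost is a relative entropy. A hydrodynamic limit computes it at distances of order $\sqrt s$ from the origin. An iteration over dyadic scales shows that smaller distances contribute little.

Let $n(s,x)\ge0$ be bounded, and supported on finitely many sites over each bounded time interval. The \emph{tilted dynamics} has rate $\tilde c_x=(1+n(s,x))c_x$ if $\zeta(x)=1$, and rate $\tilde c_x=c_x/(1+n(s,x))$ if $\zeta(x)=0$. It starts from the same product measure as $\P_\rho$. In its \emph{pinned} version we set $\zeta_0(0)=0$, $\tilde c_0=0$ and $n(s,0)=0$. Denote the law by $Q$ and the generator by $\tilde\Omega$, and put $q_x=|\tilde c_x-c_x|$. In both versions,
\begin{equation}\label{kill}
\tilde\Omega\zeta(x)=\Omega\zeta(x)-q_x .
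\end{equation}
By Girsanov's formula, site $x$ produces relative entropy at rate $\tilde c_x\log(\tilde c_x/c_x)-\tilde c_x+c_x$. At an unpinned site this is at most $\frac12nq_x$, and $q_x\le nc_x$. So the relative entropy on $[0,t]$ satisfies
\begin{equation}\label{ent}
\mathrm{Ent}_t(Q\,|\,\P_\rho)\le\log\frac1\rho+\int_0^tE_Q\Big[q_0+\frac12\sum_xn(s,x)q_x\Big]ds .
\end{equation}

For large $S$, define
\[
u^S_s(y)=\zeta_{Ss}(x_S(y)),\qquad
\mu^S(ds,dy)=\frac{\log S}{8\pi\gamma}\,c\big(x_S(y),\eta_{Ss}\big)\,ds\,dy .
\]
We regard $u^S$ as a Skorokhod path in the weak-$*$ compact set of measurable functions $\R^2\to[0,1]$. We regard $\mu^S$ as a measure on $[0,\infty)\times\R^2_*$, with the vague topology.

\begin{lemma}\label{Lhydro}
Consider tilted dynamics, pinned or not and possibly depending on $S$, such that
\[
\frac{8\pi\gamma S}{\log S}\,n\big(Ss,x_S(y)\big)\longrightarrow B(s,y)
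\]
locally uniformly on $[0,\infty)\times\R^2_*$, with $B$ continuous. Every sequence $S\to\infty$ has a subsequence along which $(u^S,\mu^S)$ converges in law to $(u,\,u(1-u)\,ds\,dy)$. Here $u$ is almost surely a weakly continuous distributional solution of
\begin{equation}\label{pde}
\partial_su=\Delta u-Bu(1-u)\ \text{ on }(0,\infty)\times\R^2_*,\qquad u_0=\beta,\qquad0\le u\le1 .
\end{equation}
The $\mu^S$-mass of each compact set is uniformly integrable along the subsequence.
\end{lemma}

\begin{proof}
Fix a horizon $s_1$ and $\psi\in C_c^\infty(\R^2_*)$ with values in $[0,1]$. We also write $\psi$ for $x\mapsto\psi(\hat x/\sqrt S)$, which is a cutoff at a scale of order $\sqrt S$. We have $0\le\la\psi,\zeta\ra\le CS$, and $|\Omega\la\psi,\zeta\ra|\le C$ by \eqref{grad}. So \eqref{kill} gives
\begin{equation}\label{balance}
E_Q\int_0^{Ss_1}\la\psi,q\ra\,ds\le CS .
\end{equation}

Use Lemma \ref{Lkey} with $\theta=0$, $\lambda=1/(\eps S)$ and $\delta=\sqrt\eps$. Then $\Phi\le C\eps S^2$ and $|(\Omega-\tilde\Omega)\Phi|\le3\eps S\la\psi,q\ra$. Up to time $Ss_1$, the Dynkin martingale of $\Phi$ under $Q$ has bracket at most $C\eps^2S^4$. Hence $E_Q\sup_{s\le s_1}|\int_0^{Ss}\Omega\Phi|\le C\eps S^2$.

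Now integrate \eqref{key} in time. Since $\cE\le CS$, we first obtain $E_Q\int_0^{Ss_1}\cC=O(S^2/\log S)$. Using this on the right side of \eqref{key} and dividing by $2\gamma S^2$, we obtain
\begin{equation}\label{repl}
\limsup_{S\to\infty}E_Q\sup_{s\le s_1}\Big|\mu^S\big(1_{[0,s]}\psi^2\big)-\int_0^s\frac{\cE(\zeta_{Sv})}{\gamma S}\,dv\Big|\le C\sqrt\eps .
\end{equation}
The last integrand is bounded uniformly in $\eps$ and $S$. As $\eps$ is arbitrary, the processes $s\mapsto\mu^S(1_{[0,s]}\psi^2)$ are uniformly integrable and asymptotically equicontinuous.

By \eqref{grad} and \eqref{kill},
\[
\int\psi u^S_s=\int\psi u^S_0+\int_0^s\!\!\int u^S_v\,\Delta\psi\,dy\,dv-\mu^S\big(1_{[0,s]}B\psi\big)+o(1),
\]
uniformly for $s\le s_1$, in probability. Indeed, the terms in $r_{ij}$ and the bracket of the martingale both have mean absolute value $O(1/\log S)$. This follows from the bound on $\int\cC$ for a slightly larger cutoff. So $(u^S,\mu^S)$ is tight, and every limit $(u,\mu)$ has $u$ weakly continuous, with $u_0=\beta$ and $\partial_su=\Delta u-B\mu$.

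It remains to identify $\mu$. Suppose that $u^S_v\to u_v$ in the weak-$*$ sense. The rescaled Fourier transforms of $\psi\zeta_{Sv}$ then converge locally uniformly and are bounded in $L^2$. The rescaled multiplier of $\lambda g_\lambda$ converges locally uniformly to $(1+\eps|\omega|^2)^{-1}$, and is uniformly small at high frequencies. Using $\zeta^2=\zeta$, we get
\[
\frac{\cE(\zeta_{Sv})}{\gamma S}\longrightarrow\int\psi^2u_v-\int\psi u_v\,(1-\eps\Delta)^{-1}(\psi u_v).
\]
As $\eps\to0$ this tends to $\int\psi^2u_v(1-u_v)$. By \eqref{repl}, $\mu=u(1-u)\,ds\,dy$.
\end{proof}

Now let $V$ be $k$-regular, where $k$ is a power of $2$, and let $N$ be given by \eqref{N}. Let $Q$ be the pinned dynamics with
\begin{equation}\label{tilt}
n(s,x)=\frac{\log(2+|x|^2)}{8\pi\gamma}\,B(s,\hat x)\quad(x\ne0),\qquad B(s,y)=\frac1sN\Big(\frac y{\sqrt s}\Big).
\end{equation}
Lemma \ref{Lhydro} applies with this $B$.

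\begin{lemma}\label{Luniq}
For $B$ as in \eqref{tilt}, the only solution of \eqref{pde} is $\bar u_s(y)=V(y/\sqrt s)$. For any continuous $B\ge0$, every solution satisfies $u\le\beta$, with equality if $B=0$.
\end{lemma}

\begin{proof}
The reaction term is locally bounded on $[0,\infty)\times\R^2_*$. By parabolic regularity, $u$ is continuous there, and its time derivative and second space derivatives are locally in every $L^p$, $p<\infty$. So It\^o's formula applies.

Let $X$ be a Brownian motion with generator $\Delta$, started at $y\ne0$. Almost surely it stays in a compact subset of $\R^2_*$ during $[0,s]$. Evaluate all functions at $(s-v,X_v)$, $0\le v\le s$. Then $u$ is a bounded local submartingale with terminal value $\beta$, and it is a martingale if $B=0$. This proves the second assertion.

By \eqref{N}, $\bar u$ solves \eqref{pde}. The process $(1-\bar u)\exp\int_0^vB\bar u$ is a nonnegative local martingale, and $1-\bar u\ge\rho$. So $\exp\int_0^sB\bar u$ is integrable. It dominates the local martingale
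\[
(u-\bar u)\exp\int_0^vB(u+\bar u-1),
\]
whose terminal value is $0$. Hence $u_s(y)=\bar u_s(y)$.
\end{proof}

We turn to small distances. In the rest of this subsection, $C$ does not depend on $k$ or $V$, while $C_V$ may. For $S\ge1$, let $\chi(s)=S^{-2}se^{-s/S}$. For $\ell\in\{1,2,4,\dots\}$, put
\[
m(\ell)=\int_0^\infty\chi(s)E_Q\zeta_s^{(\ell)}\,ds,\qquad
\bar q(\ell)=\int_0^\infty\chi(s)E_Q\sum_{x\in\Lambda_\ell}q_x\,ds .
\]

\begin{lemma}\label{Linner}
If $k$ is large enough in terms of the rates, then $\bar q(\ell)\le C_V(\ell/\sqrt S)^3$ for $\ell\le\sqrt S$.
\end{lemma}

\begin{proof}
Since $|y|^2N(y)\to k^2$, we can choose $s_\ell=C_V\ell^2\ge\ell^2$ so that
\[
n(s,x)\ge\frac{k^2\log(2\ell)}{C\ell^2}\qquad\text{for }s\ge s_\ell,\ x\in\Lambda_{R\ell}\setminus\{0\}.
\]
Every discordant bond has an end $x$ with $\zeta(x)=1$. This end is not the origin, and there $q_x=nc_x\ge n/C$. Consequently,
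\begin{equation}\label{cq}
\sum_{\Lambda_{2\ell}}c_x\le\frac{C\ell^2}{k^2\log(2\ell)}\sum_{\Lambda_{R\ell}}q_x\qquad(s\ge s_\ell).
\end{equation}

Let $\ell\le\sqrt S$. Then $|\chi'|\le2\chi/\ell^2$ on $[\ell^2,\infty)$, and $|\chi'|\le S^{-2}$ everywhere. For a local function $0\le F\le C$ and $\sigma\in\{0,s_\ell\}$, integration by parts gives
\begin{equation}\label{ibp}
\ell^2\Big|\int_\sigma^\infty\chi\,E_Q\tilde\Omega F\,ds\Big|\le2\int_0^\infty\chi\,E_QF\,ds+C_V\frac{\ell^4}{S^2}.
\end{equation}
Let $\psi$ be a standard cutoff at scale $\ell$. By \eqref{grad}, $|\Omega\la\psi,\zeta\ra|\le C\zeta^{(R\ell)}$. Taking $F=\ell^{-2}\la\psi,\zeta\ra$ and $\sigma=0$, and using \eqref{kill}, we obtain
\begin{equation}\label{qm}
\bar q(\ell)\le Cm(R\ell)+C_V\ell^4/S^2 .
\end{equation}

Set $m(1/2)=0$. We claim that for $\ell\le\sqrt S/R$,
\begin{equation}\label{rec}
m(\ell)\le m(\ell/2)+\frac Ck\,m(R^2\ell)+C_V\frac{\ell^4}{S^2}.
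\end{equation}
Times $s<s_\ell$ have $\chi$-mass at most $C_V\ell^4/S^2$, so we need only consider $s\ge s_\ell$. We use the $\ell^1$ Poincar\'e inequality on an $L\times L$ grid. It states that the mean absolute deviation of a function from its average is at most $C/L$ times the sum of its absolute increments over bonds.

First let $\ell\le k$. The Poincar\'e inequality gives $\zeta^{(\ell)}-\zeta^{(\ell/2)}\le C\ell^{-1}\sum_{\Lambda_\ell}c_x$. For $\ell=1$ this holds with $\zeta^{(1/2)}=0$, because the origin is pinned. By \eqref{cq}, the right side is at most $Ck^{-1}\sum_{\Lambda_{R\ell}}q_x$. Then \eqref{qm} gives \eqref{rec}.

Now let $\ell>k$, and put $b=\ell/k$. Apply Lemma \ref{Lkey} with $\theta=0$, $\lambda=b^{-2}$ and $\delta=1$. By \eqref{cq}, \eqref{green} and the bound $|(\Omega-\tilde\Omega)\Phi|\le3b^2\la\psi,q\ra$,
\begin{equation}\label{Eb}
\cE\le-\tilde\Omega\Phi+Cb^2\Big(\zeta^{(R\ell)}+\sum_{\Lambda_{R\ell}}q_x\Big).
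\end{equation}
Cut $\Lambda_\ell$ into squares of side $b$. By the last bound in \eqref{green}, the absolute differences between the averages of $\zeta$ on adjacent squares sum to at most $C\cE/b^2$. The Poincar\'e inequality on the grid of squares gives
\[
\zeta^{(\ell)}-\zeta^{(\ell/2)}\le\frac{C\cE}{b\ell}.
\]
Insert \eqref{Eb} and integrate against $\chi$ over $[s_\ell,\infty)$. Apply \eqref{ibp} to $F=\Phi/(b\ell)^2\le C\zeta^{(2\ell)}$, and use \eqref{qm}. Since $b/\ell=1/k$, this proves \eqref{rec}.

Let $M=\sup_\ell m(\ell)(\sqrt S/\ell)^3$, which is finite. By \eqref{rec}, together with $m\le1$ for $\ell>\sqrt S/R$,
\[
M\le\Big(\frac18+\frac Ck\Big)M+C_V .
\]
For large $k$ this gives $M\le C_V$, and the lemma follows from \eqref{qm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Since $Q(T_t=t)=1$, the quantity $H(t)$ is at most the right side of \eqref{ent}. Consider the part of that integral over $[S,2S]$, where $\chi\ge1/(CS)$.

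On $\Lambda_\ell\setminus\Lambda_{\ell/2}$, for $\ell\le\sqrt S$, we have $n\le C_V\ell^{-2}\log S$. By Lemma \ref{Linner}, the sites with $|\hat x|\le\delta\sqrt S$, including the origin, contribute at most
\[
C_VS\sum_{\ell\le C\delta\sqrt S}\frac{\log S}{\ell^2}\Big(\frac\ell{\sqrt S}\Big)^3\le C_V\,\delta\log S ,
\]
where the sum is over powers of $2$. For the other sites, use $q_x\le nc_x$ and Lemmas \ref{Lhydro} and \ref{Luniq}. They contribute at most
\[
\frac{\log S}{16\pi}\Big(\int_1^2\!\!\int B^2\,\bar u(1-\bar u)\,dy\,ds+o(1)\Big)
=\frac{\log S}{16\pi}\big(I(V)\log2+o(1)\big).
\]
Sum over $S=2^j\le t$, divide by $\log^2t$, and let $t\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}

We condition on persistence and average the rescaled mean density over logarithmic time. We show that the radial part $V$ of any limit belongs to $\cV_\rho$, and that the entropy of the conditioned law bounds $I(V)$.

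By monotonicity it suffices to take $t=2^J$, along a sequence that realizes the lower limit. Let $Q=\P_\rho(\,\cdot\mid T_t=t)$. Its relative entropy with respect to $\P_\rho$ is $H=H(t)$. By Proposition \ref{P1}, $H\le CJ^2$.

Let $H[s,s']\ge0$ be the increment of the relative entropy of the path between times $s$ and $s'$. Put $H_j=H[2^j,2^{j+1}]$. Then $\sum_jH_j\le H$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\sum_{j<J}\sqrt{jH_j}\le CJ^2 .
\end{equation}

Let $F$ be a local function, smooth in time. The conditional entropy inequality, applied to the exponential martingale of $F$, gives
\begin{equation}\label{expm}
E_Q\Big[F(s',\zeta_{s'})-F(s,\zeta_s)-\int_s^{s'}\big(\partial_vF+e^{-F}\Omega e^F\big)dv\Big]\le H[s,s'] .
\end{equation}
Suppose that $F$ depends only on the sites in $\Lambda$ and that one flip changes it by at most $b$. Apply \eqref{expm} to $zF$ with $|z|\le1/b$, and optimize over $z$. This gives
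\begin{equation}\label{mart}
\Big|E_Q\Big[F(s',\zeta_{s'})-F(s,\zeta_s)-\int_s^{s'}(\partial_v+\Omega)F\,dv\Big]\Big|
\le2b\Big(\sqrt{H[s,s']\,\mathcal N}+H[s,s']\Big),
\end{equation}
where $\mathcal N=E_Q\int_s^{s'}\sum_\Lambda c_x\,dv$.

In the next two lemmas $S=2^j$ with $\sqrt J/2\le j<J$, so that $H\le C\log^4S$. A bar denotes the $Q$-expectation averaged over $[S,2S]$. For $\ell$ a power of $2$, we now write $m(\ell)=\overline{\zeta^{(\ell)}}$.

\begin{lemma}\label{Lact}
For $1\le\ell\le\sqrt S$,
\[
\ell^{-2}\sum_{\Lambda_\ell}\bar c_x\le\frac C{\log(2\ell)}\big(m(R\ell)+S^{-1/4}\big).
\]
The average of $\bar c_x$ over any square of side at least $\sqrt S$ is at most $C/\log S$.
\end{lemma}

\begin{proof}
For bounded $\ell$, use $\sum_{\Lambda_\ell}c_x\le C\sum_{\Lambda_{R\ell}}\zeta(x)$. For large $\ell$, apply Lemma \ref{Lkey} with a standard cutoff, $\theta=0$, $\lambda=1/\ell$ and $\delta=1$. It gives
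\[
(G_\lambda-C)\,\cC\le\Omega\Phi+C\ell^2\zeta^{(R\ell)}.
\]
By \eqref{mart} with $\mathcal N\le CS\ell^2$,
\[
|\overline{\Omega\Phi}|\le CS^{-1}\big(\ell^3+\ell^2\sqrt{HS}+\ell H\big)\le C\ell^2S^{-1/4}.
\]
This proves the first bound. The argument applies to boxes with any centre, so the second bound follows by covering.
\end{proof}

The next lemma carries the condition at a single site up to the diffusive scale.

\begin{lemma}\label{Lzero}
For all $\ell$, we have $m(\ell)\le C(\ell/\sqrt S)^{1/2}\big(1+\sqrt{H_j/j}\big)$.
\end{lemma}

\begin{proof}
Put $e(\ell)=(\ell/\sqrt S)^{1/2}\ge S^{-1/4}$ and $h=1+\sqrt{H_j/j}$.

For neighbours $x,x'$, (V1) gives $\Omega\zeta(x)\ge\zeta(x')/C-C\zeta(x)$. By \eqref{mart}, $|\overline{\Omega\zeta(x)}|\le CS^{-1/4}$. Since $\bar\zeta(0)=0$, induction along paths shows that for each fixed $\ell_1$,
\begin{equation}\label{micro}
m(\ell)\le C_{\ell_1}\,e(\ell)\qquad(\ell\le\ell_1).
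\end{equation}

Fix a smooth, radial, compactly supported probability density $\varphi$ that is positive on $D^{-1/2}[-1,1]^2$. We may assume that $\varphi(\hat x/\ell)$ is supported in $\Lambda_{R\ell/2}$. Let $K$ be a large power of $2$. By Newton's theorem, the equation
\[
\Delta\Theta=\varphi-K^2\varphi(K\,\cdot)
\]
has a smooth solution supported in the smallest centred disc that contains the support of $\varphi$.

For $K\le\ell\le\sqrt S/R$, apply \eqref{grad} to $\phi(x)=\Theta(\hat x/\ell)$. Taylor's formula gives
\[
m(\ell)\le Cm(R\ell/K)+C_K\Big(\frac{m(R\ell)}\ell+\ell^{-2}\sum_{\Lambda_{R\ell}}\bar c_x+\big|\overline{\Omega\la\phi,\zeta\ra}\big|\Big),
\]
where the first constant does not depend on $K$. By \eqref{mart} and Lemma \ref{Lact},
\[
\big|\overline{\Omega\la\phi,\zeta\ra}\big|\le C_K\Big(\frac{\ell^2}S+\frac\ell{\sqrt S}\sqrt{\frac{H_j}{\log\ell}}+\frac HS\Big)\le C_K\,e(\ell)h .
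\]
In the last step we used $\ell/\log\ell\le C\sqrt S/j$. Applying Lemma \ref{Lact} once more, we get
\[
m(\ell)\le Cm(R\ell/K)+\frac{C_K}{\log\ell}\,m(R^2\ell)+C_K\,e(\ell)h .
\]

Let $M=\sup_\ell m(\ell)/e(\ell)$, which is finite, and let $\ell_1\ge K$. Use \eqref{micro} for $\ell\le\ell_1$, the bound $m\le1$ for $\ell>\sqrt S/R$, and the last display in between. Then
\[
M\le\Big(\frac C{\sqrt K}+\frac{C_K}{\log\ell_1}\Big)M+C_{K,\ell_1}h .
\]
Choose $K$, and then $\ell_1$, so that the bracket is at most $1/2$.
\end{proof}

Let $t_0=2^{\lceil\sqrt J\rceil}$. Let $\pi_J$ be the probability on $[t_0,t]$ with density proportional to $s^{-1}\log s$. Its normalizing constant is asymptotic to $\frac12\log^2t$, and it gives mass at most $Cj/J^2$ to $[2^j,2^{j+1}]$. Define
\[
V_J(y)=\int E_Q\zeta_s(x_s(y))\,\pi_J(ds),\qquad
A_J(y)=\int\frac{\log s}{8\pi\gamma}E_Q\,c\big(x_s(y),\eta_s\big)\,\pi_J(ds).
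\]
By Lemma \ref{Lact}, we can pass to a subsequence along which $V_J\to V_\infty$ in the weak-$*$ sense and $A_J\,dy\to A$ vaguely on $\R^2$.

\begin{lemma}\label{Llimit}
With $\varphi$ as above, the limits satisfy:
\begin{itemize}
\item[(i)] $A\le V_\infty(1-V_\infty)\,dy$;
\item[(ii)] $\eps^{-2}\int_{|y|\le\eps}V_\infty\le C\sqrt\eps$ for $\eps>0$;
\item[(iii)] $\big|K^{-2}\int\varphi(y/K)V_\infty(y)\,dy-\beta\big|\le C/K$ for $K\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $\theta\in[0,1]$ and $\psi\in C_c^\infty(\R^2)$ with values in $[0,1]$. On a dyadic interval $[S,2S]\subset[t_0,t]$, use Lemma \ref{Lkey} with the cutoff $\psi(\hat x/\sqrt s)$ and $\lambda=S^{-1}\log^3S$. Then $G_\lambda\sim\log S/(4\pi\gamma)$, and the term in $Z$ is $o(S)$. Also $\Phi\le CS/\lambda$ and $|\partial_s\Phi|\le C/\lambda$. Applying \eqref{mart} to $(S/s)^2\Phi$, with $\mathcal N\le CS^2$, gives
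\[
\big|\overline{(S/s)^2\,\Omega\Phi}\big|\le C\lambda^{-1}\log^2S=o(S).
\]
Now use $\cE\le\|w\|^2$ and $(\zeta-\theta)^2=(1-2\theta)\zeta+\theta^2$. Divide \eqref{key} by $2\gamma s$, take expectations and integrate against $\pi_J$. Letting $J\to\infty$ and then $\delta\to0$, we get
\[
\int\psi^2\,dA\le\int\psi^2\big((1-2\theta)V_\infty+\theta^2\big)\,dy .
\]
So $A$ has a density bounded by $(1-2\theta)V_\infty+\theta^2$. Minimizing over rational $\theta$ gives (i).

(ii) Average Lemma \ref{Lzero}, with $\ell$ of order $\eps\sqrt S$, against $\pi_J$, and use \eqref{CS}.

(iii) Let $s\in[2^j,2^{j+1}]\subset[t_0,t]$ and $\phi(x)=(\gamma K^2s)^{-1}\varphi(\hat x/(K\sqrt s))$. The entropy inequality and Hoeffding's lemma give $|E_Q\la\phi,\zeta_0-\beta\ra|\le C\|\phi\|\sqrt H=o(1)$. By \eqref{grad}, $|\Omega\la\phi,\zeta\ra|\le C/(K^2s)$.

Apply \eqref{mart} to $\la\phi,\zeta\ra$ on $[0,2^{\lceil j/2\rceil}]$, with the trivial bound on $\mathcal N$. The error there is $o(1)$. Then apply it on each later interval $[2^i,2^{i+1}\wedge s]$, where Lemma \ref{Lact} gives $\mathcal N\le C2^iK^2s/i$. We obtain, uniformly in $s$,
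\[
\big|E_Q\la\phi,\zeta_s\ra-\beta\big|\le\frac C{K^2}+\frac CK\sum_{j/2\le i\le j}2^{(i-j)/2}\sqrt{H_i/i}+o(1).
\]
By \eqref{CS}, the sum has bounded $\pi_J$-average. This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Let $N\in C_c^\infty(\R^2)$. Apply \eqref{expm} on $[t_0,t]$ to $F=-\la n_s,\zeta\ra$, where
\[
n_s(x)=\frac{\log s}{8\pi\gamma s}\,N\Big(\frac{\hat x}{\sqrt s}\Big).
\]
The boundary terms are $O(\log t)$. With $\cL^*N=\Delta N-\frac12y\cdot\nabla N-N$, we have
\begin{gather*}
e^{-F}\Omega e^F=\Omega F+\frac{1+o(1)}2\sum_xn_s(x)^2c_x,\\
(\partial_s+\cA)n_s(x)=\frac{\log s}{8\pi\gamma s^2}\Big(\cL^*N\Big(\frac{\hat x}{\sqrt s}\Big)+o(1)\Big),
\end{gather*}
and the last error is supported on $O(s)$ sites. By Lemma \ref{Lact}, the terms of \eqref{grad} containing $r_{ij}$ contribute $O(1)$ per dyadic time interval. Divide by $\log^2t$ and use Lemma \ref{Llimit}(i). This gives
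\begin{equation}\label{dual}
\lim\frac H{\log^2t}\ge\frac1{16\pi}\Big(\int V\,\cL^*N-\frac12\int N^2V(1-V)\Big)
\end{equation}
for $V=V_\infty$ and every $N$. By rotating $N$, we see that \eqref{dual} holds for every rotation of $V_\infty$. Its right side is convex in $V$. So it also holds for the rotational average of $V_\infty$, which we call $V$ from now on. This $V$ inherits (ii) and (iii) of Lemma \ref{Llimit}.

By \eqref{dual}, the functional $N\mapsto\int V\cL^*N$ is bounded in the norm of $L^2(V(1-V)dy)$. The Riesz representation theorem gives $\cL V=N_*V(1-V)$ for some $N_*$ in that space. The supremum over $N$ of the right side of \eqref{dual} is therefore $I(V)/(32\pi)$.

It remains to check that $V\in\cV_\rho$. We have $\cL V\in L^2$. By elliptic regularity $V\in H^2_{\rm loc}$, so $V$ is continuous, and (ii) gives $V(0)=0$. Integrating the radial equation gives
\[
V'(r)=r^{-1}e^{-r^2/4}\int_0^rze^{z^2/4}\cL V(z)\,dz,\qquad
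\int_0^\infty|V'|\,dr\le\int_0^\infty e^{z^2/4}\xi(z)|\cL V(z)|\,z\,dz .
\]
The function $e^{z^2/4}\xi(z)$ is logarithmic at $0$ and $O(z^{-2})$ at infinity, so it belongs to $L^2(z\,dz)$. Thus $V$ has a limit at infinity, which equals $\beta$ by (iii).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Apply Lemmas \ref{Lhydro} and \ref{Luniq} with $n=0$ and no pinning. Then $\mu^S$ converges to $\rho(1-\rho)\,ds\,dy$, in probability and in mean. By translation invariance, this gives \eqref{flip}.

Identity \eqref{grad} also holds for $\eta$, with $-r_{ij}$ in place of $r_{ij}$. The argument below uses only this identity and (V1), so it suffices to prove \eqref{surv} for $\zeta$. Let $\zeta$ have finite support, and put $|\zeta|=\sum_x\zeta(x)$ and $\cC=\sum_xc_x\le C|\zeta|$. The mass $|\zeta_t|$ is a time changed simple random walk, with total jump rate $\cC$, absorbed at $0$. Let $\sigma_n$ be its hitting time of $\{0,n\}$. From any initial mass at most $n$,
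\begin{equation}\label{jumps}
\E\int_0^{\sigma_n}\cC\,ds\le n^2 .
\end{equation}
We use Lemma \ref{Lkey} with $\psi\equiv1$. By \eqref{green}, $\lambda\Phi\le|\zeta|\,\|\lambda g_\lambda\|\,\|\zeta\|$, and so
\begin{equation}\label{low}
|\zeta|\big(1-C\sqrt{\lambda|\zeta|}\big)\le\cE\le|\zeta| .
\end{equation}

\emph{Exit times.} Suppose that the mass lies in $(n/2,2n)$, and take $\lambda=1/(Cn)$ with $C$ large. Then $\Phi\le Cn^2$, and \eqref{key} and \eqref{low} give
\[
n/4\le-\Omega\Phi+C\log(2n)\,\cC .
\]
By \eqref{jumps}, the mean exit time from $(n/2,2n)$ is at most $Cn\log(2n)$.

Observe the mass each time it reaches a different power of $2$. It is halved with probability $2/3$, and from mass $1$ it dies with probability $1/2$. So each power of $2$ is visited a bounded mean number of times. Therefore, from any configuration of mass at most $n$,
\begin{equation}\label{exit}
\E\sigma_n\le Cn\log(2n),\qquad\E\sigma_n^2\le Cn^2\log^2(2n).
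\end{equation}
The second bound follows from the first by the Markov property. From mass $1$, the difference $\sigma_{2^{i+1}}-\sigma_{2^i}$ vanishes outside an event of probability $2^{-i}$. Minkowski's inequality then gives
\begin{equation}\label{exit1}
\E\sigma_n^2\le Cn\log^2(2n)\qquad\text{if }|\zeta_0|=1 .
\end{equation}

\emph{The diffusion limit.} Start from arbitrary configurations of mass $n=\lfloor bt/\log t\rfloor$, and put $X^t_s=t^{-1}\log t\,|\zeta_{ts}|$. Take $\lambda=\sqrt{\log t}/t$, and stop the process at $\sigma_{n'}$, where $n'=\lfloor Kt/\log t\rfloor$ and $K>b$.

By \eqref{low}, $\cE=(1+o(1))|\zeta|$. Both $\Phi$ and the $L^2$ norm of its Dynkin martingale are at most $3n'/\lambda=o(t^2/\log t)$, by \eqref{jumps}. Integrate \eqref{key}, and let $t\to\infty$ and then $\delta\to0$. This shows that the bracket of the martingale $X^t$ satisfies
\[
\la X^t\ra_s-8\pi\gamma\int_0^sX^t_v\,dv\longrightarrow0
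\]
locally uniformly, in probability, up to the stopping time. The jumps of $X^t$ tend to $0$ and $K$ is arbitrary. By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, $X^t$ converges to the Feller diffusion
\[
dX=\sqrt{8\pi\gamma X}\,dW,\qquad X_0=b,\qquad\text{for which }\ P(X_s>0)=1-e^{-b/(4\pi\gamma s)} .
\]
Survival probabilities converge as well. Indeed, by \eqref{exit} and the gambler's ruin formula, a state with $X^t\le\eps^2$ survives a further rescaled time $\sqrt\eps$ with probability at most $C\sqrt\eps$.

\emph{Conclusion.} From mass $1$, the level $n$ is reached with probability $1/n$. By \eqref{exit1}, $\P(\sigma_n>\eps t)\le Cb\,\eps^{-2}t^{-1}\log t$. By the strong Markov property at $\sigma_n$, every limit point of $(t/\log t)\,\P(|\zeta_t|>0)$ lies between
\[
\frac{1-e^{-b/(4\pi\gamma)}}b\qquad\text{and}\qquad\frac{1-e^{-b/(4\pi\gamma(1-\eps))}}b+\frac{Cb}{\eps^2}.
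\]
Let $b\to0$ and then $\eps\to0$. \qed

\subsection{Proof of Theorem \ref{T3}}

Let $p_v$ be the transition kernel of $\cA$, and let $\phi_s=\int_0^{t-s}p_v\,dv$. Then $(\partial_s+\cA)\phi_s=-1_{\{0\}}$. Identity \eqref{grad} extends to summable test functions, so
\[
t-T_t=\la\phi_0,\zeta_0\ra+\int_0^t\sum_{i,j}\la\nabla_i\nabla_j\phi_s,r_{ij}\ra\,ds+M_t ,
\]
where $M$ is a martingale with bracket $\int\sum_x\phi_s(x)^2c_x\,ds$. The first term has mean $\beta t$ and variance at most $\|\phi_0\|^2\le Ct$.

The Fourier transform of $\nabla_i\nabla_j\phi_s$ is
\[
\frac{(e^{\mathrm i\omega_i}-1)(e^{\mathrm i\omega_j}-1)}{\hat a(\omega)}\Big(1-e^{-(t-s)\hat a(\omega)}\Big).
\]
Its derivatives of order $l$ are bounded by $C_l|\omega|^{-l}$, uniformly in $s$ and $t$. By Mikhlin's multiplier theorem, these kernels define uniformly bounded convolution operators on $\ell^{3/2}(\Z^2)$. Apply this bound to the stationary field $r_{ij}$ restricted to a large box, and let the box grow. We get
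\[
\E_\rho\big|\la\nabla_i\nabla_j\phi_s,r_{ij}\ra\big|^{3/2}\le C\,\E_\rho|r_{ij}(0)|^{3/2}\le C\,\E_\rho\,c(0,\eta_s).
\]
By \eqref{flip} and H\"older's inequality, the second term has $L^1$ norm $O(t\log^{-2/3}t)$. This is $o(t/\sqrt{\log t})$.

For the martingale, we have
\[
\frac{\log t}{t^2}\la M\ra_t=8\pi\int_{[0,1]\times\R^2}\big(\gamma\phi_{ts}(x_t(y))\big)^2\,\mu^t(ds,dy).
\]
By the local central limit theorem, $\gamma\phi_{ts}(x_t(y))$ converges in $L^2(dy)$, uniformly in $s$, to
\[
\Gamma_s(y)=\int_0^{1-s}\frac{e^{-|y|^2/4v}}{4\pi v}\,dv,\qquad\text{and}\qquad\int_0^1\!\!\int\Gamma_s^2\,dy\,ds=\frac{\log2}{4\pi}.
\]
The mean density of $\mu^t$ does not depend on $y$, and its integral over $s\in[0,1]$ is bounded. So, up to an arbitrarily small error in $L^1$, we may replace the integrand by a fixed continuous function with compact support in $[0,1]\times\R^2_*$. Since $\mu^t\to\rho(1-\rho)\,ds\,dy$, the normalized bracket converges in probability to $2\rho(1-\rho)\log2$. The jumps of $M$ are $O(\log t)$. The martingale central limit theorem gives the first assertion.

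For the second assertion, fix a nonzero $\psi\in C_c^\infty(\R^2_*)$ with values in $[0,1]$. Let $Q$ be the unpinned tilted dynamics with
\[
n(s,x)=\frac{K\log t}{8\pi\gamma t}\,\psi\Big(\frac{\hat x}{\sqrt t}\Big).
\]
By \eqref{ent} and \eqref{balance}, $\mathrm{Ent}_t(Q\,|\,\P_\rho)\le CK\log t$. Lemma \ref{Lhydro} applies with $S=t$ and $B=K\psi$, and every limit satisfies $1-u\ge\rho$ by Lemma \ref{Luniq}. Testing \eqref{pde} against $\psi$ gives
\[
K\rho\int_0^1\!\!\int\psi^2u\,dy\,ds\le C .
\]
For $K$ large and then $t$ large, there is therefore a site $x$ with $E_Q\int_0^t\zeta_s(x)\,ds\le(1-\alpha)t/2$. By Markov's inequality, the event $\{\int_0^t\eta_s(x)\,ds\ge\alpha t\}$ has $Q$-probability at least $1/2$. The entropy inequality and translation invariance give
\[
-\log\P_\rho(T_t\ge\alpha t)\le2\,\mathrm{Ent}_t(Q\,|\,\P_\rho)+2\log2\le CK\log t .
\]
This completes the proof. \qed

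\end{document}
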